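# Rank bounds the width and the Heegaard genus of a 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed orientable hyperbolic 3-manifold whose fundamental group has $k$ generators can be swept out with area arbitrarily close to $4\pi(k-1)$. We deduce that the Heegaard genus of every closed orientable 3-manifold is bounded by a function of its rank. We also prove McMullen's conjecture on embedded balls in convex cores, and show that closed hyperbolic 3-manifold groups do not have fixed price.

## 1. Introduction

All 3-manifolds are orientable. The *rank* of a connected 3-manifold $M$ is the least number of generators of $\pi_1M$. It is at most the Heegaard genus $g(M)$.

### Previous results

**Rank and genus.** The two can differ, by Boileau–Zieschang [BZ] and, for hyperbolic manifolds, by Li [Li]. It has been open whether genus is bounded by any function of rank. For hyperbolic manifolds, Biringer and Souto [BS] gave a bound depending on the rank and on a lower bound for the injectivity radius. Zevenbergen [Ze] settled the closed arithmetic case, and recorded the general hyperbolic case as open in October 2026.

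**McMullen's conjecture.** In 1989 McMullen [Mc] asked whether rank bounds the radius of an embedded ball in the convex core of a hyperbolic 3-manifold. Known bounds depend on the Heegaard genus of a closed manifold [BCW], on the topological type [Bo2], or on rank and injectivity radius [BS]. The closed arithmetic case is in [Ze].

**Expansion and cost.** Lackenby [La] bounded $h(M)\operatorname{vol}(M)$ linearly in $g(M)$, where $h$ is the Cheeger constant. Abért and Nikolov [AN] deduced that either the ratio of genus to rank is unbounded or some hyperbolic 3-manifold group lacks fixed price. A group without fixed price, an amalgam of a free group with a direct product, was recently announced in [OA].

### New results

Write $|E|$ for the volume of a set and $P(E)$ for its perimeter.

**Theorem 1.** Let $N$ be a complete hyperbolic 3-manifold whose convex core $N_0$ is compact and has nonempty interior. Suppose $\pi_1N$ is generated by $k$ elements, and put $m=k+b_1(\partial N_0)$. For all $A>4\pi(m-1)$ and $\delta>0$ there are sets
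$$\emptyset=E_0\subset E_1\subset\dots\subset E_n$$
in the 2-neighbourhood of $N_0$ such that $N_0\subset E_n$, $P(E_i)\le A$ and $|E_i\setminus E_{i-1}|\le\delta$.

If $N$ is closed then $m=k$. In general $m\le 3k$, because $b_1(\partial N_0)\le 2b_1(N_0)$.

**Theorem 2.** There is a universal constant $c$ such that $g(M)\le c^{\,k}$ for every closed 3-manifold $M$ of rank $k$. The same holds for finite-volume hyperbolic 3-manifolds. If $M$ is closed, hyperbolic and non-Haken, then $g(M)\le ck$.

**Theorem 3.** If the convex core of a complete hyperbolic 3-manifold of rank $k$ contains an embedded ball of radius $R$, then $\cosh R\le 6k-1$. If the manifold is closed, then $\cosh R\le 2k-1$.

**Theorem 4.** Every closed hyperbolic 3-manifold $M$ satisfies
$$h(M)\operatorname{vol}(M)\le 8\pi(\operatorname{rank}M-1).$$
Moreover, $\pi_1M$ has two chains of finite-index normal subgroups with trivial intersection, one with positive rank gradient and one with rank gradient zero. Hence $\pi_1M$ does not have fixed price.

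We do not decide whether genus is bounded *linearly* in rank for Haken manifolds.

### The method

The starting point is Agol's argument in [A1, Theorem 3.2 and Lemma 5.3]. He bounds the volume of a finite-volume manifold using facts about groups of infinite covolume. His generators cannot satisfy their relation inside a submanifold of negative Euler characteristic. So the disc spanning the relation must fill the manifold, and an isoperimetric inequality applies.

We use the same principle for arbitrary generating sets: the relators cannot all die in a proper mean-convex submanifold. We contract the relators a little at a time. After each step we enclose what has been built in a mean-convex domain, and replace it by the convex core of the subgroup that the generators generate *in that domain*. Gauss–Bonnet bounds the boundary area of this core in terms of the number of generators. Thus area does not accumulate, however long the relators are.

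## 2. Three lemmas

Fix $N,m,A,\delta$ as in Theorem 1. Let $N_r$ be the closed $r$-neighbourhood of $N_0$, so that $N_r=N$ when $N$ is closed. Sets of finite perimeter are taken modulo null sets. We use the standard inequality
$$P(E\cap F)+P(E\cup F)\le P(E)+P(F)\tag{1}$$
and the $L^1$-compactness of $\mathcal P=\{E\subset N_2: P(E)\le A\}$.

For bounded $E$ we also have
$$P(E\cap N_1)\le P(E)-|E\setminus N_1|.\tag{2}$$
Indeed, the distance $d$ to $N_0$ is locally $C^{1,1}$ off $N_0$, and $\Delta d\ge2\tanh d>1$ off $N_1$. Apply the divergence theorem to $\nabla d$, cut off near $N_0$. This gives $P(E\cup N_1)\ge P(N_1)+|E\setminus N_1|$, and (2) follows from (1).

A *chain* is a sequence $\emptyset=E_0\subset\dots\subset E_n$ in $\mathcal P$ with $|E_i\setminus E_{i-1}|\le\delta$. A member of $\mathcal P$ is *small* if it is contained in the last term of some chain. We must show that some small set contains $N_0$.

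The first lemma is an uncrossing argument of the kind used in graph searching [BiS].

**Lemma 2.1.** If $E$ is small, $E'\in\mathcal P$ and $|E'\setminus E|\le\delta$, then $E'$ is small.

*Proof.* Take a chain with $E\subset E_n$. Let $G$ minimize perimeter subject to $E\cap E'\subset G\subset E_n$. Each $E_i\cup G$ is a competitor, so (1) gives $P(E_i\cap G)\le P(E_i)$. Hence $(E_i\cap G)$ is a chain ending at $G$.

The set $G\cap E'$ is also a competitor, so $P(G\cup E')\le P(E')\le A$. Since $|E'\setminus G|\le\delta$, we may append $G\cup E'$ to this chain. ∎

In particular, the small sets form a closed, hence compact, subset of $\mathcal P$.

Call a compact smooth domain *mean-convex* if its boundary, possibly empty, has strictly positive mean curvature. The sign is chosen so that small balls are mean-convex.

**Lemma 2.2.** Let $U\subset N_1$ be open and small, with $P(U)<A$. Every compact $K\subset U$ lies in the interior of a small mean-convex domain $W\subset N_1$.

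*Proof.* Choose $r>0$ so that the closed balls of radius $2r$ centred in $K$ are embedded, lie in $U$, and have volume at most $\delta$. Choose $\eta\in(0,1)$ with $P(U)+\eta|N_2|\le A$. Choose a smooth function $\psi\ge\eta$ that equals $\eta$ off $U$ and exceeds $(1+2r\coth r)/r$ on the $r$-neighbourhood of $K$.

Let $W$ minimize
$$J(E)=P(E)-\int_E\psi$$
among small sets. If $E\subset N_2$ and $J(E)\le J(U)$, then $P(E)\le P(U)+\eta|N_2|\le A$. Since $J(W)\le J(U)$, Lemma 2.1 gives
$$J(W)\le J(E)\quad\text{for all }E\subset N_2\text{ with }|E\setminus W|\le\delta.\tag{3}$$
Taking $E=W\cap N_1$ and using (2) and $\eta<1$, we find $W\subset N_1$.

Let $B=B(x,r)$ with $x\in K$. Put $V=(\rho/r)\nabla\rho$ on $B$, where $\rho$ is the distance to $x$. Then $|V|\le1$ and $\operatorname{div}V<\psi$. We have
$$P(B)=\int_B\operatorname{div}V,\qquad P(B\cap W)\ge\int_{B\cap W}\operatorname{div}V.$$
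By (1),
$$J(W\cup B)\le J(W)+\int_{B\setminus W}(\operatorname{div}V-\psi).$$
So (3) forces $B\subset W$.

Finally, (3) says that $W$ minimizes $J$ under all changes supported in a sufficiently small ball. In dimension three, such a minimizer has smooth embedded boundary of mean curvature $\psi>0$. This is the standard regularity theorem for prescribed mean curvature; see [ZZ, §2]. ∎

Let $g_0$ denote the hyperbolic metric. In a complete manifold of pinched negative curvature with nontrivial fundamental group and no parabolics, the *convex core* $C$ is the smallest nonempty closed totally convex subset. Write $C_s$ for its closed $s$-neighbourhood.

**Lemma 2.3.** Let $W\subset N$ be a connected mean-convex domain with $\partial W\neq\emptyset$, and let $K\subset\operatorname{int}W$ be compact. Let $H\le\pi_1W$ be noncyclic and generated by $m$ elements, and let $A'>4\pi(m-1)$.

Then $\operatorname{int}W$ has a complete metric $g_1\ge g_0$ of pinched negative curvature, equal to $g_0$ near $K$, with the following property. The cover $Y$ corresponding to $H$ has compact convex core $C$, and $\operatorname{Area}(\partial C_s)<A'$ for some $s>0$.

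*Proof.* Fix $\varepsilon>0$ with $4\pi(m-1)e^{2\varepsilon}<A'$.

*Step 1: the metric.* Let $t=-\operatorname{dist}(\cdot,\partial W)$ on $W$. Choose a collar $\{-\tau\le t\le0\}$ disjoint from $K$ on which $t$ is smooth, $\Delta t>0$ and $|\operatorname{Hess}t|\le\Lambda$. Shrink it so that $\tau\le1/\Lambda$.

Let $\zeta(t)$ be smooth and nondecreasing, equal to $0$ near $-\tau$ and to $1$ on $[-\tau/2,0]$. For $\lambda>0$ put
$$q(t)=\frac{\lambda\,\zeta(t)}{|t|(|t|+\lambda)},\qquad u=\int_{-\tau}^tq,\qquad g_1=e^{2u}g_0,$$
with $u=0$ off the collar. Then $q'\ge q/|t|\ge\Lambda q$ and $0\le u\le\log(1+\lambda/|t|)$.

Consider a tangent plane with $g_0$-unit normal $\nu$, and put $\alpha=\langle\nu,\nabla t\rangle^2$. The conformal change formula for its curvature is
$$e^{2u}\sec_{g_1}=-1-q'(1-\alpha)-q\bigl(\Delta t-\operatorname{Hess}t(\nu,\nu)\bigr)-q^2\alpha.$$
Since $\operatorname{Hess}t(\nabla t,\cdot)=0$, we have $\operatorname{Hess}t(\nu,\nu)\le\Lambda(1-\alpha)$. Therefore
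$$\sec_{g_1}\le-e^{-2u}.\tag{4}$$
Near $\partial W$, the metric $g_1$ is a constant multiple of $(|t|+\lambda)^2t^{-2}g_0$. So it is complete, and its curvature tends to a negative constant at infinity. Its curvature is therefore pinched negative, say bounded below by $-b^2$.

Let $W_0$ be $W$ with the collar $\{t>-\lambda^{2/3}\}$ removed. As $\lambda\to0$, we have $\max_{W_0}u\to0$ and $q(-\lambda^{2/3})\to\infty$. The conformal change replaces each principal curvature $\kappa$ of $\partial W_0$ by $e^{-u}(\kappa+q)$. Fix $\lambda$ so small that $u<\varepsilon$ on $W_0$ and $\partial W_0$ is strictly $g_1$-convex.

*Step 2: compactness of the core.* The preimage of $W_0$ in the universal cover is connected and locally convex, hence convex. So $\pi_1W$ is word hyperbolic, and $C$ projects into $W_0$. By (4), the curvature near $C$ is at most $-e^{-2\varepsilon}$.

The manifold $W$ is irreducible, has nonempty boundary, and has no $\mathbb Z^2$ in its fundamental group. By Thurston's hyperbolization theorem, $\pi_1W$ is isomorphic to a convex cocompact Kleinian group of infinite covolume. By another theorem of Thurston, finitely generated subgroups of such a group are convex cocompact [Mo, Proposition 7.1].

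Thus $H$ is quasiconvex in $\pi_1W$, and its orbits are quasiconvex in the universal cover of $(\operatorname{int}W,g_1)$. In pinched negative curvature, the convex hull of a quasiconvex set lies within bounded distance of it [Bo1, §2.5]. Hence $C$ is compact.

*Step 3: an upper bound for one principal curvature.* Steps 3 and 4 adapt Kleiner's convex hull argument [Kl]; compare [A2]. The distance to $C$ is convex and locally $C^{1,1}$ off $C$. So $\partial C_s$ is a $C^{1,1}$ surface, with principal curvatures $0\le\kappa_1\le\kappa_2$ almost everywhere.

First, a smooth function $\phi$ with positive definite Hessian at $x\in C$ cannot have a local maximum on $C$ at $x$. Otherwise, subtract a small multiple of $\operatorname{dist}(x,\cdot)^2$ to make the maximum strict. Take a small closed ball $B$ about $x$ on which $\phi$ is convex, and a number $\beta<\phi(x)$ with $\phi<\beta$ on $C\cap\partial B$. Then $C\setminus\{z\in B:\phi(z)>\beta\}$ is nonempty, closed and totally convex. This contradicts the minimality of $C$.

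We claim that if $2b^2s^2<1$, then
$$\kappa_1\le2b^2s\quad\text{almost everywhere on }\partial C_s.\tag{5}$$
Suppose this fails at a point $y$ of twice differentiability. Work in the universal cover, and let $x\in C$ be the point nearest to $y$. Take a smooth surface $\Sigma$ tangent to $\partial C_s$ at $y$, with both principal curvatures equal to $2b^2s$ there. Near $y$, the set $C_s$ lies on the inner side of $\Sigma$.

Along the segment from $y$ to $x$, the shape operators of the inward parallel surfaces of $\Sigma$ satisfy the Riccati equation $\mathcal S'=\mathcal S^2+\mathcal R$, with $-b^2\le\mathcal R\le0$. They stay finite because $2b^2s\cdot s<1$, and they stay at least $b^2s$. So the outward normal coordinate $\rho$ of $\Sigma$ is smooth near the segment, and $e^\rho$ has positive definite Hessian at $x$.

If $z\in C$ is near $x$, flowing $z$ along $\nabla\rho$ for time $s$ gives a point of $C_s$ near $y$. Hence $\rho(z)\le-s=\rho(x)$. So $e^\rho$ has a local maximum on $C$ at $x$. This contradiction proves (5).

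*Step 4: the area.* The compact 3-manifold $C_s$ has nonempty boundary and fundamental group $H$. Therefore
$$\chi(\partial C_s)=2\chi(C_s)\ge2(1-m).$$
Put $a(s)=\operatorname{Area}(\partial C_s)$. This function is locally Lipschitz, and $a'(s)=\int_{\partial C_s}(\kappa_1+\kappa_2)\ge0$ for almost every $s$.

The Gauss equation and Gauss–Bonnet hold in integrated form for $C^{1,1}$ surfaces, by smoothing. With (5) they give, for almost every small $s$,
$$e^{-2\varepsilon}a(s)\le4\pi(m-1)+\int_{\partial C_s}\kappa_1\kappa_2\le4\pi(m-1)+2b^2s\,a'(s).$$
Since $\int_0^1a'\le a(1)<\infty$, the last term is arbitrarily small for suitable such $s$. Our choice of $\varepsilon$ then gives $a(s)<A'$. ∎

## 3. Proof of Theorem 1

Put $\Gamma=\pi_1N$ and $S=\partial N_0$, which is empty when $N$ is closed. We use two standard facts [Th, Chapter 8]. The area of $S$ is $2\pi|\chi(S)|$, and every point of $S$ is interior to a geodesic segment of $N$ contained in $S$.

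Form a complex $X$ by joining a wedge of $k$ circles to each component of $S$ by an arc. Then $\pi_1X$ is generated by $m$ elements. Choose a $\pi_1$-surjective map $f_0:X\to N_0$ that is the inclusion on $S$ and is piecewise geodesic elsewhere. As $\Gamma$ is finitely presented, the kernel of $(f_0)_*$ is normally generated by finitely many loops $\ell_1,\dots,\ell_r$.

Fix $A'$ with $4\pi(m-1)<A'<A$. A *state* consists of:

- a small open set $U\subset N_1$ with $P(U)<A$;
- a map $f:X\to U$ that is the inclusion on $S$ and is homotopic to $f_0$ in $N$;
- rectifiable loops $c_1,\dots,c_r$ in $U$, with $c_j$ freely homotopic to $f\circ\ell_j$ **in $U$**.

A state is *tight* if $P(U)<A'$.

**A tight state exists.** Let $U_s$ be the open $s$-neighbourhood of $f_0(X)$. The Minkowski content of this compact rectifiable set equals its area [Fe, 3.2.39]. By the coarea formula,
$$\liminf_{s\to0}P(U_s)\le2\operatorname{Area}(S)=4\pi|\chi(S)|\le4\pi(m-1).$$
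Choose $s<1$ with $|U_s|\le\delta$ and $P(U_s)<A'$. Then $U_s$ is small. Choose any rectifiable representatives $c_j$ in $U_s$, and let $L$ be their total length.

Assume from now on that no small set contains $N_0$.

**Tightening.** *Any state can be replaced by a tight state without lengthening any $c_j$.*

Let $K\subset U$ be the union of $f(X)$ and the images of homotopies from $f\circ\ell_j$ to $c_j$. It is compact and connected. Apply Lemma 2.2, and let $W$ be the component containing $K$ of the resulting domain. Then $W$ is small. Its boundary is nonempty, since otherwise $W=N$.

The group $H=f_*\pi_1X\le\pi_1W$ is generated by $m$ elements and surjects onto $\Gamma$. Apply Lemma 2.3, obtaining a cover $p:Y\to\operatorname{int}W$, a core $C$ and a number $s$. Lift $f$ to $\hat f:X\to Y$. Lifting the homotopies gives closed lifts $\hat c_j$ of the loops $c_j$.

We have $\hat f(S)\subset C$. Otherwise the distance to $C$ has a positive maximum on $\hat f(S)$. Since $g_1=g_0$ near $S$, the maximum point is interior to a geodesic segment in $\hat f(S)$. The distance is convex, so it is constant and positive along this segment. That is impossible in negative curvature.

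Let $\Pi:Y\to C$ be the nearest-point retraction. It is 1-Lipschitz and homotopic to the identity. Put
$$U'=p(\operatorname{int}C_s),\qquad f'=p\,\Pi\hat f,\qquad c_j'=p\,\Pi\hat c_j.$$
As $p$ is open and $C_s$ is compact, $\partial U'\subset p(\partial C_s)$. Since $g_1\ge g_0$, this gives $P(U')<A'$. Also $U'\subset W$, so $U'$ is small.

The map $f'$ is the inclusion on $S$, and the lifted homotopies project under $p\,\Pi$ to homotopies in $U'$. So we have a tight state. No length has increased, because $g_1=g_0$ on $K$ and $g_1\ge g_0$ everywhere.

**Shortening.** Fix $\theta>0$ so that balls of radius $\theta$ centred in $N_1$ are embedded, have volume at most $\delta$, and have perimeter less than $A-A'$.

There is $\sigma>0$ such that every closed curve in $\mathbb H^3$ with length in $[\theta,L]$ has a subarc of length $\theta$ whose endpoints are at distance at most $\theta-\sigma$. Otherwise Arzelà–Ascoli would produce a closed geodesic in $\mathbb H^3$.

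Take a tight state of total length at most $L$ in which some $c_j$ is nonconstant. This loop is null-homotopic in $N$, so it lifts to a closed curve in $\mathbb H^3$. If its length is less than $\theta$, contract it to one of its points. Otherwise replace a subarc as above by its chord.

Either homotopy takes place in the convex set $B\cap\operatorname{int}N_1$, for an open ball $B$ of radius $\theta$ centred on $c_j$. Add this set to $U$. By (1) and (2) the perimeter stays below $A$, and by Lemma 2.1 the enlarged set is small. We obtain a state, which we tighten.

**Conclusion.** Each round makes another loop constant or reduces the total length by at least $\sigma$. So we reach a state in which all $c_j$ are constant.

Construct $W,H,Y$ for this state as in the tightening step. Every $\ell_j$ dies in $H$, so $H\to\Gamma$ is an isomorphism. Both $Y$ and $N$ are aspherical, so $Y\to N$ is a homotopy equivalence.

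If $N$ is closed, this is impossible, because $Y$ is noncompact and so $H_3(Y)=0$.

If $N$ is not closed, then $[S]=0$ in $H_2(N)$ implies $\hat f_*[S]=0$ in $H_2(Y)$. Hence $[S]=0$ in $H_2(W)$. For $x\in\operatorname{int}N_0$, however, $[S]$ is the image of a generator under
$$H_3(N,N\setminus x)\to H_2(N\setminus x),$$
and this map is injective since $H_3(N)=0$. So $x\in W$. Thus the small set $W$ contains $N_0$, a contradiction. ∎

## 4. Proofs of Theorems 3 and 4

Let $A\downarrow4\pi(m-1)$ and $\delta\downarrow0$ in Theorem 1. Compactness and lower semicontinuity of perimeter show that for every measurable $B\subset N_0$ there is a set $E$ with
$$|E\cap B|=\tfrac12|B|,\qquad P(E)\le4\pi(m-1).\tag{6}$$

*Proof of Theorem 3.* Suppose first that the convex core is compact, and let $B$ be the embedded ball. The least area needed to bisect a hyperbolic ball is that of an equatorial disc, namely $2\pi(\cosh R-1)$ [BCW, §3]. So (6) gives $\cosh R\le2m-1$, which yields both bounds.

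For the general case we approximate, as in [A1, Lemma 3.1]. Every torsion-free nonelementary $k$-generator Kleinian group is a geometric limit of torsion-free $k$-generator groups with compact convex core. This combines three known results:

- it is a strong limit of geometrically finite groups [NS, §12], [Oh2];
- a geometrically finite group is a strong limit of geometrically finite groups without rank one cusps [Ab], [Oh1];
- such a group is a geometric limit of its hyperbolic Dehn fillings [Th], [BO], [Br].

Let $R'<R$. By geometric convergence, the concentric ball of radius $R'$ eventually embeds in the approximating manifolds. Its closure lies in the interior of the convex hull of finitely many loxodromic fixed points. These points are limits of fixed points of the approximating groups, so the ball eventually lies in their convex cores. Hence $\cosh R'\le6k-1$. Let $R'\to R$. ∎

*Proof of Theorem 4.* The inequality is (6) with $B=M$.

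For the chains, we use congruence covers, following [LLR]. Embed $\Gamma=\pi_1M$ in $\mathrm{SL}_2$ of a number field, and restrict scalars to $\mathbb Q$. The Zariski closure projects onto every $\mathrm{SL}_2$ factor, so its identity component is semisimple. By [SV, Theorem 1], the quotients of $\Gamma$ modulo square-free integers with sufficiently large prime factors form an expander family.

Take products of increasingly many such primes. The kernels form a normal chain $(\Gamma_n)$ with trivial intersection. By [Bk], the corresponding covers satisfy $h(M_n)\ge h_0>0$. Therefore the rank gradient satisfies
$$\lim_n\frac{\operatorname{rank}\Gamma_n-1}{[\Gamma:\Gamma_n]}\ge\frac{h_0\operatorname{vol}(M)}{8\pi}>0.$$

On the other hand, $M$ virtually fibres [A3]. So $\Gamma$ has subgroups of bounded rank and arbitrarily large finite index. Let $\Delta_n$ be the intersection of all subgroups of index at most $n$. By Schreier's inequality, $(\Delta_n)$ has rank gradient zero.

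For a normal chain with trivial intersection, the associated free profinite action has cost equal to one plus the rank gradient [AN, Theorem 1]. The two actions therefore have different costs. ∎

## 5. Counting incompressible surfaces

Theorem 1 will let us cut a manifold into pieces of genus $O(k)$. The next result bounds the number of pieces.

**Proposition 5.1.** Let $M$ be a closed hyperbolic 3-manifold of rank $k$. Let $F_1,\dots,F_n$, with $n\ge2$, be disjoint closed connected orientable incompressible surfaces. Suppose no complementary piece is a product $F\times I$. Then
$$\sum_i2^{\,1-3g(F_i)}\le k-1.$$

We first prove an inequality for actions on trees. It is modelled on Linnell's inequality for finite edge groups [Ln] and uses Stallings folds. Hill [Hi] proves related bounds in terms of heights of subgroups.

Let $\Gamma$ act without inversions on a tree $T$ having at least one edge. For $B\le\Gamma$, let $\operatorname{Fix}B$ be the set of edges fixed by $B$. If this set is nonempty, let $\operatorname{ht}B$ be the supremum of the lengths $j$ of chains
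$$\operatorname{Fix}B_0\supsetneq\dots\supsetneq\operatorname{Fix}B_j=\operatorname{Fix}B,\qquad B_i\le\Gamma.$$

**Lemma 5.2.** Suppose that $\Gamma$ is generated by $k$ elements, $T/\Gamma$ is finite, all stabilizers are finitely generated, and no vertex stabilizer fixes an edge. Then
$$\sum_{e\in E(T/\Gamma)}2^{-\operatorname{ht}\Gamma_e}\le k-1.$$

*Proof.* Put $\mu(B)=2^{-\operatorname{ht}B}$ if $B$ fixes an edge, and $\mu(B)=0$ otherwise. Then $\mu$ is conjugation invariant, depends only on $\operatorname{Fix}B$, and has $\mu(1)=1$. It drops by a factor of at least two when $\operatorname{Fix}B$ shrinks.

Write $\vee$ for the join of subgroups. For $B\le X$ and any subgroup $D$,
$$\mu(B\vee D)-\mu(X\vee D)\le\mu(B)-\mu(X).\tag{7}$$
Indeed, equality holds if $\operatorname{Fix}X=\operatorname{Fix}B$ or $\operatorname{Fix}(B\vee D)=\operatorname{Fix}B$. Otherwise $\mu(X)$ and $\mu(B\vee D)$ are both at most $\mu(B)/2$.

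For a $\Gamma$-graph $Z$ with finite quotient, define
$$\Phi(Z)=\sum_{e\in E(Z/\Gamma)}\mu(\Gamma_e)-\sum_{v\in V(Z/\Gamma)}\mu(\Gamma_v).$$
A suitable subdivision $Z$ of the Cayley graph maps equivariantly to $T$, taking edges to edges, and $\Phi(Z)=k-1$. The map is onto. For its image is an invariant subtree, and the stabilizer of a vertex outside that subtree would fix an edge.

A *fold* equivariantly identifies two edges $a=[v,x]$ and $b=[v,y]$ that have the same image in $T$. Let $A,B,X,Y$ be the stabilizers of $a,b,x,y$, so that $A\le X$ and $B\le Y$. We check that a fold does not increase $\Phi$.

1. Suppose $b=\gamma a$. Then $y=\gamma x$, and $A,X$ become $A\vee\langle\gamma\rangle$ and $X\vee\langle\gamma\rangle$. Apply (7).
2. Suppose $a,b$ lie in different orbits, and so do $x,y$. The edge orbits merge with stabilizer $A\vee B$, and the vertex orbits merge with stabilizer $X\vee Y$. Add the following two instances of (7):
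$$\mu(A\vee B)-\mu(X\vee B)\le\mu(A)-\mu(X),$$
$$\mu(X\vee B)-\mu(X\vee Y)\le\mu(B)-\mu(Y).$$
3. Suppose $a,b$ lie in different orbits and $y=\gamma x$. The change in $\Phi$ is
$$[\mu(A\vee B)-\mu(B)]+[\mu(X)-\mu(A)]-\mu(X\vee\langle\gamma\rangle)\le0.$$

Finitely many folds turn $Z$ into $T$. To see this, note that there are finitely many orbits and the stabilizers in $T$ are finitely generated. So $T$ is obtained from $Z$ by equivariantly identifying finitely many pairs of vertices and pairs of edges. Two vertices with the same image are identified by folding the backtracks in the image of a path between them. Two edges with the same image then need one more fold.

Hence $\Phi(T)\le k-1$. The vertex terms of $\Phi(T)$ vanish by hypothesis. ∎

*Proof of Proposition 5.1.* Let $T$ be the tree dual to the lifts of the $F_i$ in $\mathbb H^3$. If a vertex stabilizer fixed an edge, some boundary component of the corresponding piece would carry its whole fundamental group. The piece would then be a product [He, Theorem 10.2]. So Lemma 5.2 applies. It remains to prove that $\operatorname{ht}\Gamma_e\le3g-1$ when $e$ corresponds to a surface $F$ of genus $g$.

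No $F_i$ is a virtual fibre. Otherwise its complement would consist of $I$-bundles, the other surfaces would be parallel to it, and some piece would be a product. By the theorem of Thurston and Bonahon [Bn], every $\Gamma_e$ is therefore quasi-Fuchsian. Its limit set $\Lambda_e$ is a Jordan curve, and the two complementary discs correspond to the two sides of the lifted surface.

Fix $e$, and let $e'\ne e$. Let $D$ be the disc of $\Lambda_e$ facing $e'$. Let $D'\subset D$ be the disc of $\Lambda_{e'}$ facing away from $e$. If $\gamma\in\Gamma_e\setminus\Gamma_{e'}$, then $e'$ and $\gamma e'$ are distinct edges on the same side of $e$ and at the same distance from it. So $D'$ and $\gamma D'$ are disjoint subdiscs of $D$. This has two consequences.

**(a)** No pair of points of $\Lambda_e\cap\Lambda_{e'}$ links a pair of points of $\gamma(\Lambda_e\cap\Lambda_{e'})$ on the circle $\Lambda_e$. Otherwise $D$ would contain disjoint crosscuts with linked endpoints.

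**(b)** If a nontrivial power of $\gamma\in\Gamma_e$ lies in $\Gamma_{e'}$, then so does $\gamma$. Indeed, the finitely many distinct discs $\gamma^iD'$ are disjoint, and each contains a crosscut of $D$ joining the two fixed points of $\gamma$. They are thus linearly ordered across $D$. As $\gamma$ preserves this order, $\gamma D'=D'$.

Now take a chain of length $j$ as in the definition of $\operatorname{ht}\Gamma_e$. Choose $e_i\in\operatorname{Fix}B_{i-1}\setminus\operatorname{Fix}B_i$, and put
$$L_i=\Gamma_e\cap\Gamma_{e_{i+1}}\cap\dots\cap\Gamma_{e_j}.$$
The group $B_i$ lies in $L_i$ but not in $L_{i-1}$, so $L_0\subsetneq\dots\subsetneq L_j=\Gamma_e$. These groups are finitely generated, being finite intersections of quasiconvex subgroups. At most one is trivial. By (b), at most one is infinite cyclic.

Give $F$ a hyperbolic metric, and identify $\Lambda_e$ with $\partial\mathbb H^2$. For noncyclic $L_i$, let $\Omega_i\subset\mathbb H^2$ be the convex hull of its limit set. By (a), if $\gamma\in\Gamma_e\setminus L_i$, then the limit sets of $L_i$ and $\gamma L_i\gamma^{-1}$ are unlinked. Consequently $\Omega_i\subsetneq\Omega_{i+1}$ for $i<j$, and no $\Gamma_e$-translate of a boundary geodesic of $\Omega_i$ meets $\operatorname{int}\Omega_i$.

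For each such $i<j$, choose a boundary geodesic of $\Omega_i$ lying in $\operatorname{int}\Omega_{i+1}$. By the previous paragraph, these project to distinct disjoint simple closed geodesics on $F$. There are at most $3g-3$ of them. So at most $3g-2$ of the $L_i$ are noncyclic, and $j\le3g-1$. ∎

## 6. Proof of Theorem 2

All implied constants in this section are universal.

### A gluing estimate

Suppose disjoint closed orientable surfaces $F$ of positive genus cut a closed manifold $M$ into pieces $Q$. Then
$$g(M)\le\sum_Qg(Q)+\sum_F\bigl(2g(F)+2\bigr).\tag{8}$$
Here $g(Q)$ allows any partition of $\partial Q$ between the two compression bodies.

To prove (8), build each $F\times I$ using $2g(F)$ one-handles. A Heegaard splitting builds $Q$ from part of its boundary using at most $g(Q)$ one-handles. Building $Q$ from all of its boundary costs at most one more one-handle per boundary component. Finally, $g(M)$ is at most the number of one-handles in any handle decomposition.

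### Closed hyperbolic manifolds

Let $M$ be closed and hyperbolic, of rank $k$. We use the Jørgensen–Thurston triangulation of the thick part, obtained by subdividing the Voronoi cells of a net ([Th, §5.11]; see [KR] for details). It provides a universal $\epsilon\in(0,1)$ and a triangulated compact submanifold $M_0\subset M$ such that:

- the complement of $M_0$ consists of disjoint solid tori;
- the injectivity radius of $M$ is at least $\epsilon$ on $M_0$;
- simplices have diameter at most $1$, and each unit ball meets $O(1)$ simplices.

*Step 1: ordering the vertices.* For a vertex $v$, let $B_v$ be the $\epsilon$-ball about $v$, and let $\omega$ be its volume. Apply Theorem 1 with $A=4\pi k$ and $\delta=\omega/4$. Let $t(v)$ be the first index with $|E_{t(v)}\cap B_v|\ge\omega/2$. List the vertices as $v_1,v_2,\dots$ in nondecreasing order of $t$.

We claim that for each $i$, only $O(k)$ edges join $\{v_1,\dots,v_i\}$ to the remaining vertices. Put $E=E_{t(v_i)}$, and let $vv'$ be such an edge, with $v$ the earlier vertex. Then
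$$|E\cap B_v|\ge\omega/2,\qquad |B_{v'}\setminus E|\ge\omega/4.$$
Lift to the ball of radius $2$ about a lift of $v$ in $\mathbb H^3$. This ball projects with bounded multiplicity, because the injectivity radius at $v$ is at least $\epsilon$. The relative isoperimetric inequality in it gives a universal positive lower bound for the perimeter of $E$ in $B(v,2)$. The balls $B(v,2)$ have bounded overlap, and vertices have bounded degree. Since $P(E)\le4\pi k$, the claim follows.

*Step 2: a handle decomposition.* Let $K_i$ be the full subcomplex on $v_1,\dots,v_i$, together with every complementary solid torus whose boundary lies in that subcomplex. Let $R_i$ be a regular neighbourhood of $K_i$ in $M$.

The surface $\partial R_i\cap M_0$ has one triangle or quadrilateral in each tetrahedron with vertices both in and out of $K_i$. By Step 1 there are $O(k)$ of these. The rest of $\partial R_i$ is parallel to proper subsurfaces of the tori $\partial M_0$, with $O(k)$ boundary circles in total. So $\partial R_i$ has total genus $O(k)$.

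To pass from $R_{i-1}$ to $R_i$, attach one handle for each new simplex. If a solid torus is added, also attach a 2-handle and a 3-handle. This uses $O(1)$ handles. Hence $M$ has a handle decomposition in which every intermediate boundary has total genus $O(k)$.

*Step 3: thin position.* Scharlemann and Thompson [ST] give a surface the complexity $\sum(2g-1)$, summed over its nonspherical components. The *width* of a handle decomposition is the list of complexities of its thick levels, arranged in nonincreasing order. Widths are compared lexicographically.

They prove that for a decomposition of least width of an irreducible manifold, the thin levels are incompressible and contain no spheres. The thick levels are Heegaard surfaces for the pieces between the thin levels.

By Step 2, every level of a least-width decomposition of $M$ has total genus at most some $w=O(k)$. So disjoint incompressible surfaces $F_1,\dots,F_n$ of genus at most $w$ cut $M$ into pieces of Heegaard genus at most $w$. If $M$ is non-Haken, then $n=0$ and $g(M)\le w$.

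In general, while $n\ge2$ and some piece is a product, delete one of its two boundary surfaces. This only adds a collar to a neighbouring piece. At the end, either $n\le1$ or Proposition 5.1 gives $n\le(k-1)2^{3w-1}$. By (8),
$$g(M)\le(n+1)w+n(2w+2)\le e^{O(k)}.$$

### Cusped hyperbolic manifolds

Let $Q$ have finite volume and rank $k$. Its closed hyperbolic Dehn fillings have rank at most $k$, so they have genus at most some $G=e^{O(k)}$.

Futer and Purcell [FP, Theorem 1.1] prove the following. Suppose the filling slopes, and all slopes meeting them once, are long enough in terms of $G$. Then every Heegaard surface of genus at most $G$ in the filled manifold is isotopic to a Heegaard surface of $Q$.

On each cusp, this condition excludes only the primitive vectors on finitely many lines in $\mathbb Z^2$. So suitable hyperbolic fillings exist, and $g(Q)\le G$.

### All closed manifolds

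We use geometrization and Weidmann's rank formula. By Grushko's theorem and subadditivity of genus under connected sum, we may assume that $M$ is irreducible with $k\ge1$.

A compact Seifert manifold of rank $r$ has genus $O(r+1)$. Indeed, its base orbifold $\mathcal O$ has an $r$-generator fundamental group. If $\chi(\mathcal O)<0$, Schreier's inequality applied to a surface cover gives $-\chi(\mathcal O)\le r-1$. So in all cases the genus of $\mathcal O$ and its numbers of boundary circles and cone points are $O(r+1)$. A vertical Heegaard splitting gives the bound.

Sol manifolds are torus bundles or unions of two twisted $I$-bundles. They have bounded genus by (8).

In the remaining nonhyperbolic case, the JSJ splitting of $\pi_1M$ is nontrivial and 4-acylindrical [WZ, Lemma 2.4]. Weidmann's theorems show that a minimal 4-acylindrical splitting of a noncyclic freely indecomposable group of rank $k$ has $O(k)$ edges [W1], and that [W2]
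$$\sum_v\operatorname{rank}\Gamma_v=O\Bigl(k+\sum_e\operatorname{rank}\Gamma_e\Bigr).$$
Here the edge groups have rank two. So there are $O(k)$ pieces, each of rank $O(k)$. Each piece is Seifert or finite-volume hyperbolic, and hence has genus at most $e^{O(k)}$. Now (8) gives $g(M)\le e^{O(k)}$. ∎
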